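\documentclass[11pt,fleqn]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\m}{\mathfrak m}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\norm}[2][]{\left\|#2\right\|_{#1}}
\DeclareMathOperator{\dist}{dist}

\newenvironment{enumroman}{\begin{enumerate}
\renewcommand{\theenumi}{$(\roman{enumi})$}
\renewcommand{\labelenumi}{$(\roman{enumi})$}}{\end{enumerate}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\title{\bf Intervals of eigenvalues and bifurcation points for the Dirichlet $p$-Laplacian}
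\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $1<p<2$ and $N\ge3$. We construct a bounded domain in $\R^N$ in which the Dirichlet spectrum of the $p$-Laplacian contains an interval. It follows that for every $\theta>0$ there is a bounded open set in which every number $\lambda\ge(1+\theta)\lambda_1$ is an eigenvalue. This is optimal, since $\lambda_1$ is always isolated. All of these eigenvalues are bifurcation points of the Br\'ezis-Nirenberg problem. The proof builds infinitely many nearly independent two-state switches into the domain.
\end{abstract}

\section{Introduction and main results}

For $p\in(1,\infty)$, the $p$-Laplacian is the operator $\Delta_pu=\operatorname{div}(|\nabla u|^{p-2}\nabla u)$. Given a bounded open set $\Omega\subset\R^N$, we study the eigenvalue problem
\begin{equation}\label{eig}
\left\{\begin{aligned}
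-\Delta_pu&=\lambda\,|u|^{p-2}u&&\text{in }\Omega\\
u&=0&&\text{on }\partial\Omega.
\end{aligned}\right.
\end{equation}
A number $\lambda$ is an eigenvalue if some $u\in W^{1,p}_0(\Omega)\setminus\set0$ satisfies
\[
\int_\Omega|\nabla u|^{p-2}\nabla u\cdot\nabla v\,dx=\lambda\int_\Omega|u|^{p-2}uv\,dx\quad\forall v\in W^{1,p}_0(\Omega).
\]
The spectrum $\sigma(\Omega)$ is the set of all eigenvalues, that is, of all critical values of the Rayleigh quotient. For $p<N$ and $p^\ast=Np/(N-p)$ we also study the Br\'ezis-Nirenberg problem
\begin{equation}\label{BN}
\left\{\begin{aligned}
-\Delta_pu&=\lambda\,|u|^{p-2}u+|u|^{p^\ast-2}u&&\text{in }\Omega\\
u&=0&&\text{on }\partial\Omega.
\end{aligned}\right.
\end{equation}
We call $\lambda$ a bifurcation point if $(\lambda,0)$ lies in the closure, in $\R\times W^{1,p}_0(\Omega)$, of the set of nontrivial solutions of \eqref{BN}.

For $p=2$ the spectrum is a divergent sequence, and Cerami et al.\ \cite{CFS} showed that solutions of \eqref{BN} bifurcate from each of its terms. For $p\ne2$, minimax methods produce a divergent sequence of eigenvalues $\lambda_k$. Perera, Squassina and Yang proved bifurcation from each $\lambda_k$ defined by the cohomological index, both for \eqref{BN} in \cite{PSY1} and for its fractional analog in \cite{PSY2}. These results do not say what lies between the $\lambda_k$. The first eigenvalue $\lambda_1(\Omega)$ of a bounded domain is simple and isolated (Anane \cite{An}, Lindqvist \cite{Li}), and $\lambda_2$ is the next one (Anane and Tsouli \cite{AT}). No gap in the spectrum above $\lambda_2$ has been established for general domains.

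The question of how large such a spectrum can be goes back to Fu\v c\'ik et al.\ \cite{FNSS}, who proved countability for related problems under strong regularity hypotheses. Eigenvalues outside the minimax sequence were found by Binding and Rynne \cite{BR} for periodic and Neumann problems with a weight or potential. Brasco and Franzina \cite{BF} obtained a nondiscrete spectrum in a disconnected set when the $L^p$ constraint is replaced by an $L^q$ constraint with $q<p$. For problem \eqref{eig} itself, Bobkov \cite{Bo} recently found a non-minimax eigenvalue for $p>2$ near $2$ and rectangles near a square, and he lists discreteness and countability of $\sigma(\Omega)$ as open. On a finite graph the spectrum is finite (Colbrook \cite{Co}).

We show that the spectrum of \eqref{eig} can have interior points, and that it need not have any gaps beyond a small neighborhood of $\lambda_1$. A domain is a connected open set.

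\begin{theorem}\label{main}
Let $1<p<2$, $N\ge3$ and $\theta>0$. There exist a bounded domain $\Omega\subset\R^N$ and numbers $\lambda_\ast<\lambda^\ast\le(1+\theta)\,\lambda_1(\Omega)$ such that
\begin{enumroman}
\item\label{main.i} every $\lambda\in[\lambda_\ast,\lambda^\ast]$ is an eigenvalue of problem \eqref{eig};
\item\label{main.ii} every $\lambda\in[\lambda_\ast,\lambda^\ast]$ is a bifurcation point of problem \eqref{BN}.
\end{enumroman}
\end{theorem}

The dilates $(\lambda_\ast/\lambda^\ast)^{i/p}\,\Omega$, $i\ge0$, have summable diameters, so disjoint translates of them fit in a bounded set. The corresponding intervals cover $[\lambda_\ast,\infty)$. This gives the following.

\begin{corollary}\label{cor}
Let $1<p<2$, $N\ge3$ and $\theta>0$. There is a bounded open set $\Omega\subset\R^N$ such that every $\lambda\ge(1+\theta)\,\lambda_1(\Omega)$ is an eigenvalue of \eqref{eig} and a bifurcation point of \eqref{BN}.
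\end{corollary}

One cannot take $\theta=0$. Indeed, only finitely many components of a bounded open set have first eigenvalue below a given bound, and each of these eigenvalues is isolated in the spectrum of its component. The corollary also shows that the customary nonresonance hypothesis $\lambda\notin\sigma(\Omega)$ can fail for all large $\lambda$.

The proof rests on an instability that occurs for $p<2$ at arbitrarily small scales. If a solution vanishes to high order along a set of codimension two, its energy decreases when it is shifted slightly up or down there. We turn this into a small cavity with two locally minimizing states of different energies. Infinitely many such switches are then attached to a fixed set. They are fed through small windows, which prevent the state of one switch from destroying the others. Their energy differences decay so slowly that the subsums fill an interval.

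\begin{remark}
Obtaining an interval of critical values from infinitely many two-state systems is the idea behind Kupka's counterexample \cite{Ku} to the Morse-Sard theorem in Hilbert space. Nonuniqueness below $\lambda_1$ for $p<2$ and a suitable forcing term was found by Fleckinger et al.\ \cite{FHTT}. Here there is no forcing term or coefficient to choose, and the switches must be produced by the domain alone.
\end{remark}

\begin{remark}
The domain in Theorem \ref{main} is not Lipschitz. Away from one point, its boundary consists locally of finitely many flat and spherical pieces. The set in Corollary \ref{cor} is disconnected. Our argument does not cover $p>2$ or $N=2$.
\end{remark}

\section{Estimates for positive solutions}

From now on $1<p<2$ and $N\ge3$. Unless stated otherwise, positive constants $c,C$ depend only on $N$ and $p$, and $f\approx g$ means $cf\le g\le Cf$. Boundary values are taken in the sense of traces, from both sides in the case of a slit.

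At a small scale, \eqref{eig} becomes
\begin{equation}\label{eq}
-\Delta_pu=\eps\,|u|^{p-2}u
\end{equation}
with $\eps>0$ small. In this section and the next, a solution means a weak solution of \eqref{eq}. The energy $E(u)=\int(|\nabla u|^p-\eps|u|^p)\,dx$ satisfies
\begin{equation}\label{mod}
E(u\vee v)+E(u\wedge v)=E(u)+E(v),
\end{equation}
where $\vee$ and $\wedge$ denote maximum and minimum.

We freely use Harnack's inequality and the local bound for a nonnegative subsolution by its $L^q$ norm, for any $q>0$ (see \cite{Tr}). We also use the local $C^{1,\alpha}$ estimates of \cite{DiB,To}. By odd reflection, these hold up to a flat piece of boundary on which the solution vanishes.

Let $U>0$ be a solution in $B_1^+=B_1\cap\set{x_1>0}$ that vanishes on $\set{x_1=0}$. Harnack chains give $U\le Cx_1^{-C}U(e_1/2)$ in $B_{7/8}^+$. The $L^q$ bound with small $q$ then gives $U\le CU(e_1/2)$ in $B^+_{3/4}$. Hopf's barrier and the $C^{1,\alpha}$ estimate now yield
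\begin{equation}\label{flat}
\partial_1U(0)\approx U(e_1/2),\qquad\left|\frac{U(x)}{x_1\,\partial_1U(0)}-1\right|\le C|x|^\alpha\quad\text{in }B_{1/2}^+.
\end{equation}

For $a,t\ge0$ let $G(a,t)=(a+t)^{p-2}t^2$, with $G(0,0)=0$, and put
\[
\D_U(\psi)=\int G(|\nabla U|,|\nabla\psi|)\,dx.
\]
The function $G$ increases in $t$, and
\begin{gather}
|\xi+\xi'|^p-|\xi|^p-p\,|\xi|^{p-2}\xi\cdot\xi'\approx G(|\xi|,|\xi'|),\label{breg}\\
G(a,t+t')\le4\,G(a,t)+4\,G(a,t'),\qquad G(a,t)\le t^p\le C\,(G(a,t)+a^p).\label{G}
\end{gather}
By \eqref{G} and H\"older's inequality, for any measurable set $Z$,
\begin{equation}\label{hold}
\D_U(\psi)+\int_Z|\nabla U|^p\,dx\le C\implies\norm[L^p(Z)]{\nabla\psi}\le C'\,\D_U(\psi)^{1/2}.
\end{equation}

The next inequality is uniform in $U$. An inequality of similar form, for the Aubin-Talenti functions, appears in Figalli and Zhang \cite{FZ}. In the next two lemmas the constants also depend on $C_0$.

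\begin{lemma}\label{poin}
Let $D$ be a bounded open set with $|D|\le C_0$, and let $U\in W^{1,p}(D)$ satisfy $U\ge0$ and $-\Delta_pU\ge0$. Then
\[
\int_DG(U,|\psi|)\,dx\le C\,\D_U(\psi)\quad\forall\psi\in W^{1,p}_0(D).
\]
\end{lemma}

\begin{proof}
By monotone convergence we may add a positive constant to $U$. Let $\vartheta=|\psi|/(U+|\psi|)$, $a=|\nabla U|$ and $t=|\nabla\psi|$. The function $\vartheta|\psi|\in W^{1,p}_0(D)$ has gradient $-\vartheta^2\nabla U+(2\vartheta-\vartheta^2)\nabla|\psi|$. Using it as a test function gives
\[
\int\vartheta^2a^p\,dx\le2\int\vartheta\,a^{p-1}t\,dx.
\]
Where $t\le\vartheta a/4$, we have $2\vartheta a^{p-1}t\le\vartheta^2a^p/2$ and $\vartheta^{2-p}t^p\le\vartheta^2a^p$. Elsewhere $\vartheta\le5t/(a+t)$, so both $\vartheta a^{p-1}t$ and $\vartheta^{2-p}t^p$ are at most $5\,G(a,t)$. Hence
\[
\int(\vartheta^2a^p+\vartheta^{2-p}t^p)\,dx\le C\,\D_U(\psi).
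\]
The function $g=(U+|\psi|)\,\vartheta^{2/p}\in W^{1,p}_0(D)$ satisfies $g^p=G(U,|\psi|)$ and $|\nabla g|^p\le C(\vartheta^2a^p+\vartheta^{2-p}t^p)$. Apply Poincar\'e's inequality to $g$.
\end{proof}

If $\eps$ is small and $U\ge0$ is a solution in $D$, then Lemma \ref{poin} and \eqref{breg} give
\begin{equation}\label{conv}
E(U+\psi)-E(U)\ge c\,\D_U(\psi)\quad\forall\psi\in W^{1,p}_0(D).
\end{equation}
So nonnegative boundary values determine a unique nonnegative solution, and it is the unique minimizer of $E$ with these values. Inequality \eqref{conv} also holds when $U\ge0$ is a supersolution and $\psi\ge0$. Together with \eqref{mod}, this shows that a nonnegative solution lies below every nonnegative supersolution with larger boundary values.

We also need a version of \eqref{conv} for perturbations that do not vanish on the whole boundary.

\begin{lemma}\label{open}
Let $D\subset D'$ be bounded open sets with $|D'|\le C_0$, and let $U\in W^{1,p}(D')$ be nonnegative and a solution in $D$. Let $\psi\in W^{1,p}(D')$, and let $\zeta:D'\to[0,1]$ be locally Lipschitz and vanish outside a set $Z$. Assume that
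\[
(1-\zeta)\psi\in W^{1,p}_0(D),\qquad P:=\int(\zeta^p+|\nabla\zeta|^p)|\psi|^p\,dx\le C_0\int_Z|\nabla\psi|^p\,dx.
\]
Put $Y=\int_Z(|\nabla U|^p+U^p)\,dx$. For small $\eps$,
\begin{gather}
\int G(U,|\psi|)\,dx\le C\,\D_U(\psi)+CP,\label{o1}\\
E(U+\psi)-E(U)-E'(U)\,\psi\ge c\,\D_U(\psi)-C\eps Y,\label{o2}\\
E(U+\psi)-E(U)\ge c\,\D_U(\psi)-CY.\label{o3}
\end{gather}
\end{lemma}

\begin{proof}
For \eqref{o1}, write $\psi=(1-\zeta)\psi+\zeta\psi$, apply Lemma \ref{poin} to the first term, and use \eqref{G}. By \eqref{G}, both $P$ and $\norm[W^{1,p}]{\zeta\psi}^p$ are at most $C(\D_U(\psi)+Y)$. So \eqref{o2} follows from \eqref{o1} and \eqref{breg}. Finally,
\[
|E'(U)\,\psi|=|E'(U)(\zeta\psi)|\le CY^{1-1/p}(\D_U(\psi)+Y)^{1/p},
\]
and Young's inequality gives \eqref{o3}.
\end{proof}

We now introduce the pieces from which $\Omega$ will be built. For an integer $k\ge2$, let
\[
\tau=\tan\frac\pi{2k},\qquad\Sigma=\set{x\in\R^N:|x_2|<\tau x_1},\qquad y=(x_1,x_2),\qquad d(x)=\dist(x,\partial\Sigma).
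\]
There is a positive $p$-harmonic function $H=H(y)$ in $\Sigma$ that vanishes on $\partial\Sigma$ and is homogeneous of some degree $\gamma$, where $\gamma\to\infty$ as $k\to\infty$ (Krol' \cite{Kr}; see also \cite{LS}). Fix $k=k(p)$ so that
\begin{equation}\label{gamma}
(\gamma-1)(2-p)>2.
\end{equation}
By homogeneity and Hopf's lemma, $|\nabla H|\approx|y|^{\gamma-1}$ and $H\approx|y|^{\gamma-1}d$.

A \emph{chamber} $Q$, with \emph{entrance} $q$, is one of the following sets:
\begin{align*}
&\text{the cell}&&Q_1=\set{x\in\Sigma:x_1<1,\ |x_i|<1\ (i\ge3)},\\
&\text{the damper}&&Q_2=\set{x\in\Sigma:1<x_1<2,\ |x_i|<1\ (i\ge3)},\\
&\text{the shell}&&Q_3(s)=\set{x\in\Sigma:1<x_1\vee|x_3|<2,\ x_1>2s,\ |x_i|<1\ (i\ge4)}.
\end{align*}
Here $0<s\le1/8$. The entrance is $q=e_1$ for the cell and $q=2e_1$ for the other two. Let
\[
W_\rho(q)=B_\rho(q)\cap\set{x_1=q_1},\qquad B_R^+(q)=B_R(q)\cap\set{x_1>q_1}.
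\]
We call $W_\rho(q)$ a \emph{window} and the spherical part of $\partial B_R^+(q)$ a \emph{cap}. For radii with $16\rho\le R\le\tau/16$, put
\[
\widehat Q=Q\cup W_\rho(q)\cup B_R^+(q).
\]
A Lipschitz function $h$ on the cap \emph{has slope $a>0$ with accuracy $\eta$} if
\[
e^{-\eta}a\,(x_1-q_1)\le h\le e^{\eta}a\,(x_1-q_1).
\]
Let $U_h$ be the positive solution in $\widehat Q$ that equals $h$ on the cap and $0$ on the rest of the boundary. For $h=x_1-q_1$ we denote it by $U_Q$, and we set $A_Q=U_Q(q-e_1/2)$. By comparison,
\begin{equation}\label{comp}
e^{-\eta}a\,U_Q\le U_h\le e^\eta a\,U_Q.
\end{equation}

\begin{lemma}\label{chamber}
For small $\eps$, the following hold uniformly in $s$, $\rho$ and $R$.
\begin{enumroman}
\item\label{ch.i} $U_Q\ge cA_Q\dist(x,\partial Q)^C$ in $Q$, and $U_Q\le CA_Q$ in $Q\setminus B_{1/4}(q)$.
\item\label{ch.ii} $c\rho^C\le A_Q\le C\rho$, and replacing $\rho$ by $\rho/2$ changes $A_Q$ by a factor between $c$ and $C$.
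\end{enumroman}
\end{lemma}

\begin{proof}
\ref{ch.i} A point at distance $\delta$ from $\partial Q$ is joined to $q-e_1/2$ by a Harnack chain of length $C\log(2/\delta)$. So $c\delta^C\le U_Q/A_Q\le C\delta^{-C}$ there. Away from the window, the extension of $U_Q|_Q$ by zero is a subsolution, and the $L^q$ bound with a small exponent gives the upper estimate.

\ref{ch.ii} Let $t=x_1-q_1$. Let $U$ be the positive solution in $B_R^+(q)$ with boundary values $t$, extended by zero to $\widehat Q$. By comparison $t\le U\le2t-t^2$ in $B_R^+(q)$, so $|\nabla U|\le C$ in $B^+_{R/2}(q)$.

Apply Lemma \ref{open} with $\psi=U_Q-U$. Take $\zeta=1$ in $Q\cup B_\rho(q)$, $\zeta=0$ in $B_R^+(q)\setminus B_{2\rho}(q)$ and $|\nabla\zeta|\le1/\rho$. The hypothesis on $P$ follows from Poincar\'e's inequality, because $\psi$ vanishes on $W_{2\rho}(q)\setminus W_\rho(q)$. Since $E(U_Q)\le E(U)$, \eqref{o3} gives $\D_U(\psi)\le C\rho^N$. Hence $\int_{B_{8\rho}(q)}|\nabla U_Q|^p\,dx\le C\rho^N$. Poincar\'e's inequality and the gradient estimate give the upper bound in
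\[
U_Q\approx|t|\quad\text{in }Q\cap\set{3\rho\le|x-q|\le6\rho}.
\]
The lower bound follows from $U_Q(q+\rho e_1/2)\ge\rho/2$, a Harnack chain through the window, and Hopf's barrier.

A Harnack chain now gives $A_Q\ge c\rho^C$, and comparison with $C\rho\,(16-(x_1+1)^2)$ gives $A_Q\le C\rho$. The solutions for $\rho$ and $\rho/2$ are comparable on $Q\cap\partial B_{3\rho}(q)$, and therefore in $Q\setminus B_{3\rho}(q)$.
\end{proof}

\section{A boundary value problem with two states}

In this section $Q=Q_1$. We couple two copies of $\widehat Q$ along the \emph{opening} $\partial\Sigma\cap B_{r_0}$, where $r_0=r_0(N,p)$ is given by Lemma \ref{edge} below. A pair $v,v'\in W^{1,p}(\widehat Q)$ is \emph{admissible with data $h,h'$} if
\[
v=h,\ v'=h'\ \text{ on the cap},\qquad v+v'=0\ \text{ on the opening},
\]
and both functions vanish on the rest of the boundary. Fix a ball $B$ whose concentric dilate $4B$ lies in $\Sigma\cap B_{r_0}$, and let
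\[
\ell(v,v')=\int_B(v-v')\,dx.
\]

\begin{proposition}\label{switch}
There are exponents $m$ and $L$, depending only on $N$ and $p$, with the following property. Let $s>0$ be small, let $s^5\le\eps\le s$, and let $K$ be the closed ball of radius $s^m$ concentric with $B$. Then there is a number $\Delta=\Delta(s,\eps,\rho,R)\in[s^L,1]$ such that the following holds.

Suppose that $h$ and $h'$ both have slope $a$ with accuracy $s^L$. Let $\m_0$ be the minimum of $E(v)+E(v')$ over admissible pairs with $v=0$ on $K$. Let $\m_1$ be the minimum under the additional constraint $\ell(v,v')\ge0$. Then
\[
\tfrac12\,(aA_Q)^p\,\Delta\le\m_1-\m_0\le2\,(aA_Q)^p\,\Delta,
\]
and every minimizer for $\m_1$ satisfies $\ell(v,v')>0$.
\end{proposition}

It is essential that the required accuracy, and the smallness of $s$, do not depend on $\rho$ and $R$. By homogeneity we may assume $aA_Q=1$. We call $h=h'=(x_1-1)/A_Q$ the \emph{ideal data}, and we put $U=U_Q/A_Q$. The proof needs three lemmas.

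\begin{lemma}\label{edge}
There is an $r_0\in(0,1/16)$ such that $U\approx H$ and $|\nabla U|\approx|y|^{\gamma-1}$ in $Z:=\Sigma\cap B_{4r_0}$.
\end{lemma}

\begin{proof}
We use two results of Lewis and Nystr\"om \cite{LN} on positive $p$-harmonic functions that vanish on a portion of the boundary of a Lipschitz domain. Near that portion, any two such functions are comparable after normalization at an interior point. Moreover, the length of the gradient is comparable to the function divided by the distance to the boundary. Both estimates are scale invariant.

By Lemma \ref{chamber}\ref{ch.i}, $U$ dominates a fixed positive $p$-harmonic function in $Q\cap\set{x_1<1/2}$ that vanishes on $\partial\Sigma$. So $U\ge cH$ in $\Sigma\cap B_c$.

The same lemma and the gradient estimate, after odd reflections in the mutually perpendicular faces, give $U\le CH$ on $Q\cap\set{x_1=1/2}$. Normalize $H$ to be small in $Q$, and let $f(t)=t-t^{1+p/\gamma}$. Since $|\nabla H|\ge cH^{1-1/\gamma}$,
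\[
-\Delta_pf(H)=-(p-1)\,f'(H)^{p-2}f''(H)\,|\nabla H|^p\ge cH^{p-1}.
\]
Thus $f(H)$ is a supersolution for small $\eps$, and $U\le CH$ in $Q\cap\set{x_1<1/2}$. The upper bound for $|\nabla U|$ follows by scaling.

Suppose that the lower bound fails for every $r_0$. Then there are such solutions $U_i$ and points $x^i\to0$ with $|\nabla U_i(x^i)|=o(|y^i|^{\gamma-1})$. Dilate by $1/|y^i|$ about the projection of $x^i$ on $\set{y=0}$, and divide by $|y^i|^\gamma$. A subsequence converges in $C^1_{\rm loc}(\overline\Sigma\setminus\set{y=0})$ to a $p$-harmonic function $V\approx H$ whose gradient vanishes at a point with $|y|=1$. This contradicts $|\nabla V|\approx V/d\approx|y|^{\gamma-1}$.
\end{proof}

For data of slope $1/A_Q$ and accuracy at most $1$, put
\[
\E(v,v')=E(v)-E(U_h)+E(v')-E(U_{h'}).
\]
We apply Lemma \ref{open} with $D=D'=\widehat Q$, with $Z$ as above, and with a fixed cutoff $\zeta\in C_c^\infty(B_{2r_0})$ equal to $1$ in $B_{r_0}$. Here $Y\le C$. The hypothesis on $P$ holds because our functions vanish on $\partial\Sigma$ outside the opening. By \eqref{o3},
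\begin{equation}\label{apr}
E(v)-E(U_h)\ge c\,\D_{U_h}(v-U_h)-C,
\end{equation}
whatever the trace of $v$ on the opening. So pairs with $\E\le1$ are uniformly bounded in $W^{1,p}(Z)$.

For the ideal data, $v+v'-2U\in W^{1,p}_0(\widehat Q)$. The two linear terms in \eqref{o2} therefore cancel, and
\begin{equation}\label{small}
\E(v,v')\ge c\,\big(\D_U(v-U)+\D_U(v'-U)\big)-C\eps.
\end{equation}

\begin{lemma}\label{break}
Let $\m$ be the minimum of $\E$ over all admissible pairs with the ideal data. There are exponents $m_1,m_2$ such that the following holds with $t=s^{m_1}$ and $\delta=s^{m_2}$. We have $\m\le-2\delta$. Moreover, if $\E(v,v')\le\m+\delta$, then, possibly after exchanging $v$ and $v'$,
\begin{equation}\label{sep}
\int_{2B}\big(t-(v-v')\big)^+dx\le t^{N+2}.
\end{equation}
In particular, $|\ell(v,v')|\ge ct$.
\end{lemma}

\begin{proof}
\emph{Step 1: the pair $(U,U)$ is unstable.} Take a cutoff $\chi\in C_c^\infty(B_{r_0})$ equal to $1$ in $B_{r_0/2}$, and a small $b>0$. The pair $(U+b\chi,U-b\chi)$ is admissible. By \eqref{breg} and Lemma \ref{edge},
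\begin{align*}
\m&\le C\int_Z(|y|^{\gamma-1}+b)^{p-2}\,b^2\,dx-c\,\eps\,b^p\,\big|\set{x\in\Sigma\cap B_{r_0/2}:U\le b}\big|\\
&\le C\,b^{\,p+2/(\gamma-1)}-c\,\eps\,b^{\,p+2/\gamma}.
\end{align*}
In the last line we used $\int_{\R^2}(1+|y|^{\gamma-1})^{p-2}\,dy<\infty$, which is \eqref{gamma}. The choice $b=\eps^{\gamma(\gamma-1)}$ gives $\m\le-s^C$. We take $m_2$ so large that $\m\le-2\delta$.

\emph{Step 2: an ordered pair.} Let $\E(v,v')\le\m+\delta$, and put $\overline v=v\vee v'$ and $\underline v=v\wedge v'$. The pair $(\overline v,\underline v)$ is admissible and has the same energy by \eqref{mod}. The trace of $\overline v$ on the opening is $|v|$. Let $V$ be the positive solution with the boundary values of $\overline v$, and let $w=V-U\ge0$. Then $(V,\underline v)$ is admissible and $\E(V,\underline v)\le\m/2$. We claim that
\begin{equation}\label{w}
w\ge2s^{m_1}\quad\text{in }2B,
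\end{equation}
with $m_1$ independent of $m_2$.

Put $\psi=\underline v-U$. Apply Lemma \ref{poin} to $w+\psi\in W^{1,p}_0(\widehat Q)$ and \eqref{o1} to $w$. This gives
\[
\int\big(G(U,w)+G(U,|\psi|)\big)\,dx\le C\big(\D_U(w)+\D_U(\psi)\big)+C\int_{\Sigma\cap B_{2r_0}}w^p\,dx.
\]
By \eqref{breg}, $\E(V,\underline v)\ge-C\eps\int_{\Sigma\cap B_{2r_0}}w^p\,dx$. So the last integral is at least $s^C$. Since $w$ is bounded in $L^{p^\ast}(Z)$, the layer $\set{d<\beta}$ contributes at most $C\beta^{p/N}$ to it. Hence there is a point $x\in\Sigma\cap B_{2r_0}$ with $d(x)\ge s^C$ and $w(x)\ge s^C$.

Next, $w$ satisfies a uniform Harnack inequality in $B_{d(x)/8}(x)$ for every $x\in\Sigma\cap B_{2r_0}$. To see this, rescale so that $d(x)=U(x)=1$. By Lemma \ref{edge}, $U\approx1$ and $|\nabla U|\approx1$ in $B_{3/4}(x)$. If $V(x)$ exceeds a large constant, then $w\approx V\approx V(x)$ in $B_{1/2}(x)$. Otherwise $V\approx1$ and $|\nabla V|\le C$ in that ball. Subtracting the two equations then shows that $w$ solves a linear divergence form equation with a bounded potential. The eigenvalues of its coefficient matrix are comparable to $(|\nabla U|+|\nabla V|)^{p-2}\approx1$, so the linear Harnack inequality applies. A chain of $C\log(1/s)$ such balls proves \eqref{w}.

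\emph{Step 3: the sign of $v-v'$.} The pair $(V,\underline v\wedge U)$ is also admissible. Hence, by \eqref{mod},
\[
\delta\ge\E(\overline v,\underline v)-\E(V,\underline v\wedge U)=\big[E(\overline v)-E(V)\big]+\big[E(\underline v\vee U)-E(U)\big].
\]
By \eqref{conv}, \eqref{hold} and Poincar\'e's inequality, $\overline v-V$ and $(\underline v-U)^+$ have $L^p(Z)$ norms at most $C\delta^{1/2}$. In $2B$ we have
\[
|v-v'|=\overline v-\underline v\ge2t-|\overline v-V|-(\underline v-U)^+.
\]
So the set $S=\set{x\in2B:|v-v'|<t}$ has measure at most $C(\delta^{1/2}/t)^p$.

Let $f$ be the truncation of $v-v'$ at the levels $\pm t$. After exchanging $v$ and $v'$ if necessary, its mean over $2B$ is nonnegative. Poincar\'e's inequality gives
\[
t\,|\set{x\in2B:f=-t}|\le C\int_{2B}|\nabla f|\,dx\le C|S|^{1-1/p}.
\]
Thus the measure of $\set{x\in2B:v-v'<t}$ is below any prescribed power of $s$ once $m_2$ is large. H\"older's inequality gives \eqref{sep}.
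\end{proof}

The energy near the entrance is much larger than the energy near the opening. For this reason a change of data cannot be handled by a cutoff near the cap. We use \eqref{mod} and homogeneity instead.

\begin{lemma}\label{transfer}
Let $(h,h')$ and $(\tilde h,\tilde h')$ be data of slope $1/A_Q$ and accuracy $\eta\le1$. Let $(v,v')$ be admissible with data $(h,h')$, and suppose that $\E(v,v')\le1$. Then there is an admissible pair $(\tilde v,\tilde v')$ with data $(\tilde h,\tilde h')$ such that
\[
\E(\tilde v,\tilde v')\le\E(v,v')+C\eta,\qquad|\tilde v-v|\le C\eta|v|,\qquad|\tilde v'-v'|\le C\eta|v'|.
\]
\end{lemma}

\begin{proof}
We treat $v$; the construction for $v'$ is the same. Let $\kappa=e^{2\eta}$, $V=U_h$ and $\widetilde V=U_{\tilde h}$, so that $V/\kappa\le\widetilde V\le\kappa V$. Writing $v=v^+-v^-$, define
\[
w=v+\zeta\big[(\kappa-1)\,v^++(1-\kappa^{-1})\,v^-\big],\qquad\tilde v=(\widetilde V\vee\kappa^{-1}w)\wedge\kappa w.
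\]
Then $\tilde v=\tilde h$ on the cap, $\tilde v=v$ on the opening, and $|\tilde v-v|\le C\eta|v|$. Since $v$ is bounded in $W^{1,p}(Z)$, we have $|E(w)-E(v)|\le C\eta$.

Let $P_+=E(w\vee V)-E(V)$ and $P_-=E(w\wedge V)-E(V)$. Both are bounded below by \eqref{apr}. Their sum $E(w)-E(V)$ is bounded above, by $\E\le1$ and \eqref{apr} for $v'$. So $|P_\pm|\le C$.

Now $\tilde v\vee\widetilde V=\widetilde V\vee\kappa^{-1}(w\vee V)$. The function $\widetilde V\wedge\kappa^{-1}(w\vee V)$ has the same boundary values as the minimizer $\kappa^{-1}V$. Hence \eqref{mod} gives
\[
E(\tilde v\vee\widetilde V)-E(\widetilde V)=\kappa^{-p}E(w\vee V)-E\big(\widetilde V\wedge\kappa^{-1}(w\vee V)\big)\le\kappa^{-p}P_+.
\]
Similarly, $\tilde v\wedge\widetilde V=\widetilde V\wedge\kappa(w\wedge V)$, and $\widetilde V\vee\kappa(w\wedge V)$ has the boundary values of $\kappa V$. So $E(\tilde v\wedge\widetilde V)-E(\widetilde V)\le\kappa^pP_-$. Adding the two inequalities gives
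\[
E(\tilde v)-E(\widetilde V)\le P_++P_-+C\eta\le E(v)-E(V)+C\eta.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{switch}]
We measure energies by $\E$, which does not change $\m_1-\m_0$. Let $t$ and $\delta$ be as in Lemma \ref{break}. Denote by $\m_0^\circ,\m_1^\circ$ the two minima for the ideal data, and set $\Delta=\m_1^\circ-\m_0^\circ$.

Take a minimizer for $\m$ with $\ell\ge ct$. Its components are solutions, so they are uniformly Lipschitz in $2B$. Cutting off the first component in $2K$ costs at most $Cs^{m(N-p)}$ in energy, and changes $\ell$ by at most $Cs^{mN}$. We can therefore fix $m$ so that
\[
\m\le\m_0^\circ\le\m_1^\circ\le\m+\delta/2.
\]

To bound $\Delta$ from below, let $(v,v')$ be a minimizer for $\m_1^\circ$. Since $\ell\ge0$, inequality \eqref{sep} holds without an exchange, and $\ell\ge ct$. So $v$ is a solution in $\widehat Q\setminus K$ and $v'$ is a solution in $\widehat Q$. By \eqref{small} and \eqref{hold}, $\norm[L^p(Z)]{v'-U}\le C\eps^{1/2}$. Interior estimates then give $v'\approx1$ in $2B$. Both functions are uniformly Lipschitz near $\partial B$, so \eqref{sep} gives $v-v'\ge t/2$ on $\partial B$. Thus
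\begin{equation}\label{order}
v\ge(1+ct)\,v'>0\quad\text{on }\partial B.
\end{equation}

For boundary values $f\ge0$ on $\partial B$, let $J(f)$ be the amount by which the minimal energy in $B$ increases when the competitors are required to vanish on $K$. The functional $J$ is homogeneous of degree $p$. It is also nondecreasing. Indeed, let $f\ge f'$, let $w$ be a minimizer for $f$ among functions vanishing on $K$, and let $w'\ge0$ be the unconstrained minimizer for $f'$. Then $w\vee w'$ has boundary values $f$, while $w\wedge w'$ has boundary values $f'$ and vanishes on $K$. So \eqref{mod} gives $J(f)\ge J(f')$. Furthermore, \eqref{conv} and Lemma \ref{poin} give
\[
J(v')\ge c\int_KG(v',v')\,dx\ge cs^{mN}.
\]

Inside $B$, replace $v$ by the unconstrained minimizer, and replace $v'$ by a minimizer among functions vanishing on $K$. Then exchange the two functions. The result is a competitor for $\m_0^\circ$. By \eqref{order},
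\[
\Delta\ge J(v)-J(v')\ge\big((1+ct)^p-1\big)J(v')\ge c\,t\,s^{mN}.
\]

Finally, fix $L>m_1+m_2+mN+1$ and let $h,h'$ have accuracy $\eta=s^L$. The construction in Lemma \ref{transfer} preserves the condition $v=0$ on $K$ and changes $\ell$ by at most $C\eta$. Transferring the ideal minimizers gives $\m_i\le\m_i^\circ+C\eta$ for $i=0,1$.

Conversely, transfer a minimizer for $\m_i$ to the ideal data. The new pair has energy at most $\m_i+C\eta\le\m+\delta$. When $i=1$ it satisfies $\ell\ge-C\eta$, and hence $\ell\ge ct$ by Lemma \ref{break}. So the original minimizer has $\ell>0$, and in both cases $\m_i^\circ\le\m_i+C\eta$. Therefore $|\m_1-\m_0-\Delta|\le C\eta\le\Delta/2$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We begin with the domain. It depends on exponents $L_1<L_2$, an integer $j_0$, and radii $R_\ast,\rho_\ast$, which will be chosen in this order. The numbers $L_1,L_2,j_0$ are large and depend only on $N$ and $p$. Let $s_j=2^{-j}$, and let $M$ be the reflection $x_3\mapsto-x_3$. Let $\omega\subset\Sigma$ be the union of the following sets.
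\begin{enumerate}
\item The \emph{room} $\omega_0=\set{x\in\Sigma:2s_{j_0}<x_1<1,\ |x_i|<1\ (i\ge3)}$.
\item For each $j\ge j_0$, the shell $s_jQ_3(s_j)$.
\item For each \emph{index} $\nu=(j,n)$ with $j\ge j_0$ and $0\le n<j^3$, the damper $z_\nu+s_j^2Q_2$, the cell $z_\nu+s_j^2Q_1$, and their images under $M$. Here $z_\nu=(3s_j/2+3ns_j^2)\,e_3$.
\item A window at the entrance of each of these chambers.
\end{enumerate}
The room and the chambers are pairwise disjoint. The entrance of the first shell lies on a face of the room, and the entrance of shell $j+1$ lies on a face of shell $j$. Each damper of index $(j,n)$ is entered from shell $j$, and each cell is entered from its damper. The \emph{exits} of a chamber are the entrances of the chambers entered from it.

The first entrance has radii $R_\ast$ and $\rho_\ast$. At the exits of shell $j$ and of its dampers we take $R=s_j^{L_1}$ and $\rho=s_j^{L_2}$, with one exception. At the entrances of the two dampers of index $(j,n)$ we take
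\begin{equation}\label{ladder}
\rho=2^{-(n\bmod j^2)}\,s_j^{L_2}.
\end{equation}

Let $\Pi_\pm$ be the reflections in the two faces of $\Sigma$, and let $\G$ be the group generated by $\Pi_+M$ and $\Pi_-M$. It has order $2k$, and $\Sigma$ is a fundamental domain for it. Let $\chi:\G\to\set{\pm1}$ be the homomorphism equal to $-1$ on both generators. Put $K_\nu=z_\nu+s_j^2K$, where $K$ is the ball in Proposition \ref{switch} for $s=s_j$. Define
\[
\Omega=\bigcup_{g\in\G}g\Big(\omega\cup\bigcup_\nu B_{r_0s_j^2}(z_\nu)\cup\bigcup_\nu B_{r_0s_j^2}(Mz_\nu)\Big)\ \Big\backslash\ \bigcup_{g\in\G}\bigcup_\nu g(K_\nu).
\]
The chambers accumulate only at $0\notin\Omega$, so $\Omega$ is open. It is connected, because the balls centered on $\set{y=0}$ join all the images of $\omega$.

We work in the space
\[
X=\set{u\in W^{1,p}_0(\Omega):u\circ g=\chi(g)\,u\ \ \forall g\in\G}.
\]
Its elements are determined by their restrictions to $\Sigma$. These vanish on $\partial\Sigma$ outside the added balls, and the only further compatibility condition is $u\circ M=-u$ on $\partial\Sigma$.

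The rescaling $u\mapsto r^{-1}u(z+r\,\cdot)$ preserves slopes, replaces $\lambda$ by $\eps=\lambda r^p$, and multiplies energies by $r^{-N}$. For $u\in X$ and $r=s_j^2$, the functions
\[
v=r^{-1}u(z_\nu+r\,\cdot),\qquad v'=r^{-1}(u\circ M)(z_\nu+r\,\cdot)
\]
form an admissible pair with $v=0$ on $K$. Any other such pair with the same data on the caps can be substituted for it without leaving $X$. Put $\ell_\nu(u)=\ell(v,v')$. Fix a ball $B_\ast\Subset\omega_0\cap\set{x_1>1/2}$, and let
\[
\ell_\ast(u)=\int_{B_\ast}u\,dx,\qquad E_\lambda(u)=\int_\Sigma\big(|\nabla u|^p-\lambda|u|^p\big)\,dx.
\]
For a set $I$ of indices, define
\[
F_\lambda(I)=\inf\set{E_\lambda(u):u\in X,\ \ell_\ast(u)=1,\ \ell_\nu(u)\ge0\ \ \forall\nu\in I}.
\]

Let $\mu=\lambda_1(\omega_0)$, which is bounded above and away from zero independently of $j_0$. Let $\varphi$ be the corresponding eigenfunction with $\ell_\ast(\varphi)=1$. Its equivariant extension is a competitor for every $I$. Let $\lambda_\ast$ be the minimum of the Rayleigh quotient on $X$, so that $\lambda_1(\Omega)\le\lambda_\ast\le\mu$. Put $\eta_j=s_{j-1}^{L+1}$.

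\begin{lemma}\label{room}
The radii $R_\ast,\rho_\ast$ can be chosen so that $\lambda_1(\Omega)\ge\mu/\min\set{2,1+\theta}$ and the following hold for all $\lambda\in[\lambda_\ast,\mu]$.
\begin{enumroman}
\item\label{r.i} $E_\lambda(u)+|\ell_\ast(u)|^p\ge c\norm[p]{\nabla u}^p$ for all $u\in X$.
\item\label{r.ii} Every $F_\lambda(I)$ is attained. At the first entrance $q$, every minimizer has slope $a_0:=\partial_1\varphi(q)$ with accuracy $\eta_{j_0}$.
\end{enumroman}
\end{lemma}

\begin{proof}
By \eqref{flat}, we can fix $R_\ast$ so that $\varphi$ has slope $a_0$ with accuracy $\eta_{j_0}/2$. Now let $\rho_\ast\to0$. A weak limit of a bounded sequence of functions in the spaces $W^{1,p}_0(\Omega)$ has zero trace on the boundary of each room $g(\omega_0)$. Outside the rooms it is supported in a ball of radius $Cs_{j_0}$, whose first eigenvalue exceeds $2\mu$. Hence $\lambda_1(\Omega)\to\mu$. Moreover, an equivariant limit $u$ has $E_\mu(u)\ge0$, with equality only if $u$ is a multiple of $\varphi$.

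If \ref{r.i} failed for all $c$ along some sequence $\rho_\ast\to0$, normalization would give a nonzero limit with $E_\mu(u)+|\ell_\ast(u)|^p\le0$. This is impossible. So \ref{r.i} holds for small $\rho_\ast$. Consequently the minima are attained, and the minimizers are uniformly bounded.

Since $F_\lambda(I)\le E_\lambda(\varphi)\to0$, the minimizers converge to $\varphi$ in $L^p$, uniformly in $\lambda$ and $I$. Near the cap they solve the equation in \eqref{eig} and vanish on the flat boundary. So they converge in $C^1$ there, which gives \ref{r.ii}.
\end{proof}

From now on $\lambda\in[\lambda_\ast,\mu]$. For a shell or damper $Q$ with an exit $q'$, let
\[
\beta(Q,q')=\partial_1U_Q(q').
\]
In the rescaled chamber, $B^+_{\tau s_j}(q')\subset Q$. For a damper, even $B^+_{\tau/2}(q')\subset Q$. So \eqref{flat} and Lemma \ref{chamber}\ref{ch.i} give
\begin{equation}\label{beta}
s_j^CA_Q\le\beta(Q,q')\le CA_Q/s_j,\qquad\beta(Q,q')\approx A_Q\ \text{ for a damper}.
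\end{equation}
Here $A_Q$ always refers to the rescaled chamber. The next lemma shows that each chamber transmits a slope almost independently of $I$, and restores its accuracy.

\begin{lemma}\label{relay}
The exponents $L_1,L_2$ can be chosen so that the following holds for all large $j_0$. Let $u$ be a minimizer for some $F_\lambda(I)$, and let $Q$ be shell $j$ or one of its dampers. Suppose that $u$ has slope $a$ with accuracy $\eta\le1$ at the entrances of $Q$ and $MQ$. Then, at each exit $q'$ of $Q$, the function $u$ has some slope $a'$ with accuracy $\eta_{j+1}$, where
\[
e^{-\eta}a\,\beta(Q,q')\le a'\le e^{\eta}a\,\beta(Q,q').
\]
\end{lemma}

\begin{proof}
Write $s=s_j$. Rescale $Q$ to unit size, and normalize so that $aA_Q=1$. There are at most $1/s$ exits. Their radii now satisfy $s^{L_1}\le R'\le s^{L_1-2}$ and $\rho'\le s^{L_2-2}$. In this proof the constants do not depend on $L_1$ and $L_2$.

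Let $D=\widehat Q\cup M\widehat Q$. Let $D'$ be the union of $D$ with all windows and chambers that can be reached through its exits. Let $U$ be the positive solution in $D$ that equals $u$ on the entrance caps and vanishes on the rest of $\partial D$. Extend it by zero to $D'$.

Replacing $u$ by $U$ in $D'$ gives a competitor for $F_\lambda(I)$, since each $\ell_\nu$ is either unchanged or becomes zero. Hence $E(u)\le E(U)$ in $D'$. By \eqref{comp}, $a':=\partial_1U(q')$ satisfies the stated bounds. By \eqref{beta}, $a'\ge s^C$.

Apply Lemma \ref{open} with $\psi=u-U$. Take $\zeta=1$ in $D'\setminus D$ and in the half-balls $B^+_{\rho'}(q')$, and $\zeta=0$ in $D$ outside the half-balls $B^+_{2\rho'}(q')$. The hypothesis on $P$ follows from Poincar\'e's inequality in these half-balls, together with Poincar\'e's inequality in $\Sigma$ for $\zeta\psi$, whose support has bounded measure. Since $|\nabla U|\le C/s$ in $B^+_{\tau s/2}(q')$, \eqref{o3} gives
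\[
\D_U(\psi)\le Cs^{-1-p}\,s^{N(L_2-2)}\le s^{L_2}.
\]
By \eqref{hold}, the $L^p$ norm of $\nabla\psi$ in $B^+_{2R'}(q')$ is at most $Cs^{L_2/2}$.

Let $\tilde u(x)=u(q'+R'x)/(a'R')$ on $T=B_2^+\setminus\overline{B_{1/2}}$. This function solves an equation of the form \eqref{eq} and vanishes on the flat part of $\partial T$. By \eqref{flat} for $U$ and Poincar\'e's inequality for $\psi$,
\[
\norm[L^p(T)]{\tilde u-x_1}\le C(R'/s)^\alpha+s^{-C}(R')^{-N/p}s^{L_2/2}.
\]
Taking first $L_1$ and then $L_2$ large makes the right-hand side smaller than any prescribed power of $s$. In particular, $\tilde u$ is bounded in $C^{1,\alpha}$ near the unit hemisphere. By interpolation we may therefore arrange that $|\nabla\tilde u-e_1|\le cs^{L+1}$ there, with $c$ small. Since $\tilde u=0$ on $\set{x_1=0}$, this gives the required accuracy.
\end{proof}

Define the \emph{nominal slope} of a chamber recursively. It is $a_0$ for the first shell, and it is multiplied by $\beta(Q,q')$ on passing through an exit $q'$ of $Q$. It depends on $\lambda$ but not on $I$, and mirror chambers have the same nominal slope. Let $T_j$ be its value for shell $j$, and let $a_\nu$ be its value for the two cells of index $\nu$.

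Let $u$ be a minimizer for some $F_\lambda(I)$. By Lemmas \ref{room} and \ref{relay} and induction, $u$ has a slope with accuracy $\eta_j$ at the entrance of shell $j$. This slope is within a factor $\exp(\sum_{i\ge j_0}\eta_i)\le2$ of $T_j$. Two more applications of Lemma \ref{relay} show that, at the entrances of the two cells of index $\nu=(j,n)$,
\begin{equation}\label{data}
u\text{ has a common slope in }[a_\nu/2,2a_\nu]\text{ with accuracy }3\eta_j\le s_j^L.
\end{equation}

In these cells $\eps=\lambda s_j^{2p}\in[s_j^5,s_j]$, so Proposition \ref{switch} applies. All cells with the same $j$ have the same radii. They therefore share the same numbers $A_Q=:A_j$ and $\Delta=:\Delta_j$. Put
\[
g_\nu=s_j^{2N}(a_\nu A_j)^p\,\Delta_j.
\]

\begin{proposition}\label{flip}
Every minimizer for $F_\lambda(I)$ satisfies $\ell_\nu(u)>0$ for all $\nu\in I$. If $F_\lambda(I)=0$, then $\lambda\in\sigma(\Omega)$. For $\nu\notin I$,
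\begin{equation}\label{inc}
g_\nu/8\le F_\lambda(I\cup\set\nu)-F_\lambda(I)\le8\,g_\nu.
\end{equation}
\end{proposition}

\begin{proof}
Restrict a minimizer to the cells of index $\nu$ and their half-balls. For its own data on the caps, it attains $\m_1$ if $\nu$ is constrained and $\m_0$ otherwise. The first assertion now follows from \eqref{data} and Proposition \ref{switch}.

Inserting a pair that attains $\m_1$ into a minimizer for $I$ gives the upper bound in \eqref{inc}. Inserting a pair that attains $\m_0$ into a minimizer for $I\cup\set\nu$ gives the lower bound.

Suppose that $F_\lambda(I)=0$, let $u$ be a minimizer, and let $\phi\in X\cap C_c^\infty(\Omega)$. The support of $\phi$ meets only finitely many cells. So $u+t(\phi-\ell_\ast(\phi)\,u)$ is a competitor for small $|t|$, and
\[
E_\lambda'(u)\,\phi=p\,\ell_\ast(\phi)\,E_\lambda(u)=0.
\]
Averaging an arbitrary test function over $\G$, with the signs $\chi$, shows that $u$ solves \eqref{eig}.
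\end{proof}

We know $\Delta_j$ only up to a power of $s_j$. The choice \eqref{ladder} compensates for this.

\begin{lemma}\label{dense}
There are $\Lambda>1$, independent of $j_0$ and $\lambda$, and $t_\ast>0$, independent of $\lambda$, with the following property. For every $t\in(0,t_\ast]$, at least $j_0$ of the numbers $g_\nu$ lie in $(t/\Lambda,t]$.
\end{lemma}

\begin{proof}
Let $j>j_0$. The constants below are independent of $j_0$. Lemma \ref{chamber}\ref{ch.ii} and \eqref{beta} show that $A_j$, and the coefficients $\beta$ of shell $j$, lie in $[s_j^C,1]$. So does $\Delta_j$. In particular,
\[
s_j^CT_j\le T_{j+1}\le T_j.
\]

Split the values $0\le n<j^3$ into $j$ consecutive blocks of length $j^2$. At neighboring exits of the shell, the coefficients $\beta$ are comparable, by \eqref{flat} and a Harnack chain of bounded length. Within a block, the coefficients of consecutive dampers are comparable, by \eqref{ladder}, \eqref{beta} and Lemma \ref{chamber}\ref{ch.ii}. So there is a $\Lambda>1$ such that $g_{(j,n+1)}\ge g_{(j,n)}/\Lambda$ within each block.

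By Lemma \ref{chamber}\ref{ch.ii} again, there is a constant $C_1$ such that the first term of each block is at least $t_j:=s_j^{C_1}T_j^p$. The last term is at most $2^{-j^2}T_j^p$, which is at most $t_{j+1}$ when $j_0$ is large. Hence, for $t\in[t_{j+1},t_j]$, each of the $j$ blocks contains a term in $(t/\Lambda,t]$.

Finally, $t_j$ decreases to $0$. By Lemma \ref{chamber}\ref{ch.ii} and \eqref{beta} for the first shell, $t_{j_0+1}$ has a positive lower bound $t_\ast$ that does not depend on $\lambda$.
\end{proof}

We take $j_0\ge64\Lambda^2$. The first part of the proof below is a nonadditive form of Kakeya's argument \cite{Ka} on subsums of a series.

\begin{proof}[Proof of Theorem \ref{main}]
\ref{main.i} By Lemma \ref{room}\ref{r.i}, a minimizer of the Rayleigh quotient on $X$ has $\ell_\ast\ne0$. Also $E_{\lambda_\ast}\ge0$ on $X$, and the minimizers for $F_\lambda$ are uniformly bounded. Therefore
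\[
-C(\lambda-\lambda_\ast)\le F_\lambda(\emptyset)\le0.
\]

Fix $\lambda$. For each integer $l\ge0$, use Lemma \ref{dense} to select exactly $j_0$ indices with $g_\nu\in(\Lambda^{-l-1}t_\ast,\Lambda^{-l}t_\ast]$. Label the selected indices $1,2,\dots$ in order of increasing $l$. Then
\begin{equation}\label{tail}
g_1>t_\ast/\Lambda,\qquad g_n\to0,\qquad\sum_{i>n}g_i\ge j_0\Lambda^{-2}g_n\ge64\,g_n.
\end{equation}
For $\lambda=\lambda_\ast$, \eqref{inc} gives $0<F_{\lambda_\ast}(\set1)\le E_{\lambda_\ast}(\varphi)$. So $\lambda_\ast<\mu$. Choose $\lambda^\ast\in(\lambda_\ast,\mu]$ with $C(\lambda^\ast-\lambda_\ast)<t_\ast/(8\Lambda)$. Then $\lambda^\ast\le(1+\theta)\lambda_1(\Omega)$, and
\[
F_\lambda(\emptyset)\le0<F_\lambda(\set1)\quad\forall\lambda\in[\lambda_\ast,\lambda^\ast].
\]

For such a $\lambda$, set $I_0=\emptyset$. If $F_\lambda(I_{n-1}\cup\set n)\le0$, put $I_n=I_{n-1}\cup\set n$. Otherwise put $I_n=I_{n-1}$ and call $n$ rejected. Let $I=\bigcup_nI_n$. A weak limit of minimizers for the sets $I_n$ satisfies all the constraints of $I$. Hence
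\[
F_\lambda(I)=\lim_{n\to\infty}F_\lambda(I_n)\le0.
\]
The index $1$ is rejected. If there were a last rejected index $n$, then \eqref{inc} and \eqref{tail} would give
\[
F_\lambda(I)\ge F_\lambda(I_{n-1})+\frac18\sum_{i>n}g_i\ge F_\lambda(I_{n-1})+8g_n\ge F_\lambda(I_{n-1}\cup\set n)>0,
\]
a contradiction. So infinitely many $n$ are rejected, and for each of them $F_\lambda(I)\ge F_\lambda(I_{n-1})>-8g_n$. Thus $F_\lambda(I)=0$, and $\lambda\in\sigma(\Omega)$ by Proposition \ref{flip}.

\ref{main.ii} Keep the same $\lambda$ and the finite sets $I_n$. Let $\mu_n\in[\lambda_\ast,\lambda]$ be the minimum of the Rayleigh quotient on the weakly closed cone
\[
X_n=\set{u\in X:\ell_\ast(u)\ge0,\ \ell_\nu(u)\ge0\ \ \forall\nu\in I_n}.
\]
By Lemma \ref{room}\ref{r.i}, each minimizer $u$ has $\ell_\ast(u)>0$. After normalization it attains $F_{\mu_n}(I_n)=0$. So, by Proposition \ref{flip}, all the inequalities defining $X_n$ are strict at $u$. Moreover,
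\[
F_\lambda(I_n)\le E_\lambda(u)\le-c\,(\lambda-\mu_n),
\]
so $\mu_n\to\lambda$. Since the set of bifurcation points is closed, it suffices to show that each $\mu_n$ belongs to it.

Let $f(\xi)=\min\set{|\xi|,1}^{p^\ast-p}|\xi|^{p-2}\xi$ and $\Phi(\xi)=\int_0^\xi f$. For $t>0$, let $u_t$ minimize
\[
\int_\Omega\big(|\nabla u|^p-p\,t^{-p}\,\Phi(tu)\big)\,dx\quad\text{on }\set{u\in X_n:\norm[L^p(\Omega)]{u}=1}.
\]
The integral of $p\,t^{-p}\Phi(tu)$ lies in $[0,1]$ and is weakly continuous. As $t\to0$, it tends to zero uniformly on bounded subsets of $X$. So $u_t$ exists, and every weak limit point of $u_t$ minimizes the Rayleigh quotient on $X_n$.

Hence, for small $t$, the finitely many inequalities defining $X_n$ are strict at $u_t$. The Lagrange multiplier rule and averaging over $\G$ show that $w_t=tu_t$ solves
\[
-\Delta_pw_t=\lambda_t\,|w_t|^{p-2}w_t+f(w_t)\quad\text{in }\Omega,\qquad\lambda_t\to\mu_n.
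\]
Since $|f(\xi)|\le|\xi|^{p-1}$, the functions $u_t$ are uniformly bounded in $L^\infty(\Omega)$. Thus $|w_t|\le1$ for small $t$, and $w_t$ is a nontrivial solution of \eqref{BN} with parameter $\lambda_t$. Finally, $w_t\to0$ in $W^{1,p}_0(\Omega)$.
\end{proof}

\end{document}
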